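# Finiteness of complex cobordism over the Chern subring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that the complex cobordism of the classifying space of any compact Lie group $G$ has a finite free resolution over the power series ring on the Chern classes of a faithful representation. This is the analogue for cobordism of the Evens–Venkov theorem. It implies that $MU^*(BG)\otimes_{MU^*}\mathbb Z$ is a finitely generated ring, as Totaro hoped. The same method gives, for every finite group and all large $n$, an exact formula for the ranks of the even and odd parts of $K(n)^*(BG)$, and of its Chern subring. These ranks are polynomials in $p^n$.

## 1. Introduction.

Fix a compact Lie group $G$ and a faithful representation $G\to U(N)$. Venkov [26] showed that the cohomology of $BG$ is a finitely generated module over the polynomial ring on the Chern classes $c_1,\dots,c_N$. For finite groups, finite generation of the cohomology ring was also proved by Evens [4]. This finiteness underlies Quillen's description of the spectrum of the cohomology ring [20], and Green and Leary's description of the spectrum of its Chern subring [7]. Green and Leary end by turning to generalized cohomology theories, a theme continued in [6].

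The universal theory with Chern classes is complex cobordism, and for it the basic finiteness theorem has been missing. Leary and Yagita [18], answering a question of Landweber, showed that Chern classes need not generate $MU^*(BG)$, even for a $p$-group. Totaro [25, §2] expressed the hope that the ring $MU^*(BG)\otimes_{MU^*}\mathbb Z$, which is the target of his refined cycle map, is always finitely generated. Venkov's argument does not apply, because $MU^*$ is not Noetherian and the relevant spectral sequence could have infinitely many differentials.

We prove that $MU^*(BG)$ is always a finitely presented module over $MU^*[[c_1,\dots,c_N]]$, and indeed that it has a finite resolution by finitely generated free modules (Theorem 5.1 and Corollary 5.2). Totaro's statement follows (Corollary 5.3). For finite $G$, the relations among the Chern classes of the irreducible representations are also finitely generated.

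Our other results concern Morava K-theory at a prime $p$. We show that a single finite presentation describes $K(n)^*(BG)$ for all large $n$ at once (Theorem 6.1). For finite $G$, let $d_n^0(G)$ and $d_n^1(G)$ be the ranks of the even and odd parts of $K(n)^*(BG)$. These are finite by a theorem of Ravenel [21]. Hopkins, Kuhn and Ravenel [10] showed that $d_n^0(G)-d_n^1(G)$ is the number of conjugacy classes of homomorphisms $\mathbb Z_p^n\to G$. This does not determine the ranks themselves, since Kriz [14] found a group with $d^1_2(G)\neq0$. We show that for every $G$ there is an $m$ such that

$$d^\epsilon_{n+r}(G)=\sum_{\alpha\in \mathrm{Hom}(\mathbb Z_p^r,G)/G} d^\epsilon_n\bigl(C_G(\alpha)\bigr)\qquad (n\ge m,\ r\ge0,\ \epsilon=0,1).$$

In particular each rank is eventually a polynomial in $p^n$ (Theorem 7.1). There is a similar formula for the Chern subring of $K(n)^*(BG)$, in which conjugacy is replaced by the elementwise conjugacy of [7] (Theorem 7.4).

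All of these results come from one induction theorem for torus actions (Theorem 4.1). It reduces questions about the image of an equivariant map to questions about a map from a sphere into a space. For such a map, Quillen's theorem that cobordism is generated in non-negative degrees takes the place of the Noetherian hypothesis. We do not obtain explicit bounds for $m$ or for the degrees of the generators.

## 2. Cobordism and Chern classes.

All rings and modules are graded, and all elements, including power series, are homogeneous. The letter $E$ denotes one of the complex oriented theories $MU$, $P(n)$ and $K(n)$, where $n\ge1$. Their coefficient rings are

$$MU^*=\mathbb Z[b_1,b_2,\dots],\qquad P(n)^*=\mathbb F_p[v_n,v_{n+1},\dots],\qquad K(n)^*=\mathbb F_p[v_n^{\pm1}],$$

with $|b_i|=-2i$ and $|v_i|=-2(p^i-1)$. There is a map $P(n)\to K(n)$, and a cofibre sequence

$$\Sigma^{2(p^n-1)}P(n)\xrightarrow{\ v_n\ }P(n)\longrightarrow P(n+1),$$

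all maps being maps of $MU$-module spectra [12, 22]. For $p=2$ the products on $P(n)$ and $K(n)$ are not commutative. This is harmless, as we only use left modules over rings concentrated in even degrees, and those rings are commutative. We need the following form of the Landweber–Yagita exact functor theorem [27, 22].

**Theorem 2.1.** *For a finite complex $F$, one has $K(n)^*(F)\cong K(n)^*\otimes_{P(n)^*}P(n)^*(F)$. If $J$ is the image in reduced $P(n)$-cohomology of a map of finite complexes, then the image in reduced $K(n)$-cohomology is $K(n)^*\otimes_{P(n)^*}J$, and $\mathrm{Tor}_i^{P(n)^*}(K(n)^*,J)=0$ for $i>0$.*

Write $X_{hG}$ for the Borel construction $EG\times_GX$. Throughout, $U$ is a finite product of unitary groups, $T$ is its diagonal torus, $N$ is the rank of $T$, and $w$ is the order of the Weyl group. The ring $R_U=E^*(BU)$ is a power series ring on the Chern classes. The ring $R_T=E^*(BT)=E^*[[x_1,\dots,x_N]]$ is free over $R_U$ on $w$ monomials in the $x_i$. For a $U$-CW complex $X$, the Leray–Hirsch theorem for the flag bundle gives a natural isomorphism

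$$E^*(X_{hT})\cong R_T\otimes_{R_U}E^*(X_{hU}).\tag{1}$$

If $G$ is a closed subgroup of $U$ and $X$ is a $G$-space, then $X_{hG}\simeq(U\times_GX)_{hU}$. As in [20], these two facts reduce our problems to the torus.

By a *finite $T$-complex* we mean a based $T$-space with the equivariant homotopy type of a finite $T$-CW complex. The base point is not counted among its cells. By Illman's theorem [11], compact smooth $T$-manifolds and finite $U$-CW complexes become finite $T$-complexes when a base point is added. For based $X$ we write $E_T^*(X)=\tilde E^*(ET_+\wedge_TX)$.

**Definition.** A module is *perfect* if it has a finite resolution by finitely generated projective modules.

If two terms of a short exact sequence are perfect, then so is the third, and summands of perfect modules are perfect. Finitely generated projective modules over $E^*$ are free. By Nakayama's lemma the same holds over $R_U$ and $R_T$.

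A finitely presented module over $MU^*$ or $P(n)^*$ is extended from a module over the subring generated by finitely many of the polynomial generators. Hence it is perfect, and its finitely generated submodules are finitely presented. It also has a finite filtration whose quotients are shifts of domains $D=E^*/\mathfrak pE^*$, with $\mathfrak p$ a prime of that subring.

Over such a $D$, the $a$-series $[a](x)$ of the formal group law is non-zero for every $a\geq1$. It is enough to check this when $a$ is prime and equal to the characteristic of $D$. In that case, for large $s$, the coefficient of $x^{a^s}$ is a unit multiple of a polynomial generator of $D$ plus a polynomial in earlier generators. All these statements hold for $K(n)$ too, with $D=K(n)^*$.

Part (a) of the next proposition is essentially due to Landweber [15].

**Proposition 2.2.** *Let $A$ be a closed subgroup of $T$, let $Q=T/A$, and put $R_A=E^*(BA)$ and $R_Q=E^*(BQ)$.*

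*(a) $R_A$ is flat over $E^*$, and is the quotient of $R_T$ by a regular sequence $y_1,\dots,y_q$, consisting of the Euler classes of a basis for the characters of $Q$.*

*(b) If $J$ is a finitely presented $E^*$-module, then $R_A\otimes_{E^*}J$ is a perfect $R_T$-module.*

*(c) If $W$ is a finite $Q$-complex with free cells, then $R_T\otimes_{R_Q}E^*_Q(W)\to E^*_T(W)$ is an isomorphism.*

*Proof.* Choose a basis $\tau_1,\dots,\tau_N$ for the characters of $T$ such that $\tau_1^{a_1},\dots,\tau_q^{a_q}$ is a basis for those of $Q$. Let $x_i$ be the Euler class of $\tau_i$, and let $y_i=[a_i](x_i)$.

Let $\Lambda$ be a flat $E^*$-algebra. For finitely presented $M$ we have $\Lambda[[x]]\otimes M=(\Lambda\otimes M)[[x]]$. This functor of $M$ is exact, so $\Lambda[[x]]$ is flat. For $D$ as above, $\Lambda\otimes D$ is a torsion-free $D$-module, so the lowest non-zero coefficient of $[a](x)$ in $D$ acts injectively on it. Thus $[a](x)$ acts injectively on $(\Lambda\otimes D)[[x]]$, and hence on $\Lambda[[x]]\otimes M$ for every finitely presented $M$. It follows that $[a](x)$ is not a zero-divisor in $\Lambda[[x]]$, and that $\Lambda[[x]]/[a](x)$ is flat.

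Adjoining the $x_i$ one at a time, we find that $y_1,\dots,y_q$ is regular in $R_T$, with flat quotient. The Gysin sequences of the tower of circle bundles from $BA$ to $BT$ identify this quotient with $R_A$. This proves (a).

The Koszul complex shows that $R_A$ is perfect over $R_T$. Tensoring a finite free resolution of $J$ with $R_A$ now gives (b).

For (c), note that $R_Q=E^*[[y_1,\dots,y_q]]$. If $M$ is an $R_Q$-module killed by the $y_i$, then (a) gives $\mathrm{Tor}^{R_Q}_i(R_T,M)=\mathrm{Tor}_i^{E^*}(R_A,M)=0$ for $i>0$. The same vanishing follows for modules killed by a power of $(y_1,\dots,y_q)$, and these include every subquotient of $E^*_Q(W)$. So both sides in (c) are cohomology theories in $W$. They agree when $W=Q_+$. □

## 3. Quillen's generation theorem.

The following result is due to Quillen [19] for $MU$, and to Boardman and Wilson [2] for $P(n)$.

**Theorem 3.1.** *Let $E$ be $MU$ or $P(n)$, and let $F$ be a finite complex. Then $E^*(F)$ is generated over $E^*$ by elements of non-negative degree. If $F$ is connected, $MU^*(F)$ is generated by $1$ and elements of positive degree.*

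**Definition.** Let $A$ be a closed subgroup of $T$. An *$A$-fixed map* is a based $T$-map
$$g\colon T/A_+\wedge S^d\to Z,$$
where $Z$ is a finite $T$-complex on which $A$ acts trivially.

Fix such a map, and regard it as a map of $Q$-spaces, where $Q=T/A\cong(S^1)^q$. Put $F_j=(S^{2j+1})^q$, so that $F_0=Q$ and $\bigcup F_j=EQ$. Then $g$ lifts to

$$g_j\colon Q_+\wedge S^d\to Z_j=F_{j+}\wedge Z,\qquad (t,s)\mapsto(t,g(t,s)).$$

All cells of $Z_j$ have isotropy group $A$ in $T$. Dividing by $Q$ gives maps

$$S^d\to B_0\subset B_1\subset\cdots\subset B=EQ_+\wedge_QZ,$$

where $B_j=Z_j/Q$ has the homotopy type of a finite complex. In each degree, $H^*(B)\to H^*(B_j)$ is an isomorphism for large $j$. Let $J\subseteq J_j\subseteq\tilde E^*(S^d)$ be the images of $\tilde E^*(B)$ and $\tilde E^*(B_j)$.

The Mittag-Leffler argument in the next proof follows Landweber [16].

**Lemma 3.2.** *For all large $j$, we have $J_j=J$.*

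*Proof.* Let $E$ be $MU$ or $P(n)$. We first show that for each $t$ the tower $\tilde E^t(B_j)$ satisfies the Mittag-Leffler condition. For $P(n)$ this is clear, as the groups are finite.

The tower of complex K-groups $\tilde K^*(B_j)$ is Mittag-Leffler, by the Atiyah–Segal completion theorem [1]. So for each $j$ there is an $l$ such that $\tilde K^*(B_l)$ and $\tilde K^*(B)$ have the same image in $\tilde K^*(B_j)$. Let $a\in\tilde H^i(B;\mathbb Q)$. Taking $j$ large and using the Chern character of $B_l$, we find $\xi\in\tilde K^i(B)$ whose Chern character in degree $i$ is a non-zero integer multiple of $a$.

Regard $\xi$ as an element of $\tilde K^0(\Sigma^eB)$, where $e\in\{1,2\}$ and $i+e=2s$. The $s$th Newton polynomial in its cobordism Chern classes is an element of $\widetilde{MU}{}^i(B)$ whose image in rational cohomology is $s!\,\mathrm{ch}_s(\xi)$. Hence there are classes $u_\lambda\in\widetilde{MU}{}^*(B)$ that map to a basis of $\tilde H^*(B;\mathbb Q)$.

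Now fix $j$, and choose $l$ so that $H^*(B;\mathbb Q)\to H^*(B_l;\mathbb Q)$ is onto in degrees up to $\dim B_j$. The Atiyah–Hirzebruch spectral sequence for $B_l$ collapses rationally. So each element of $\widetilde{MU}{}^t(B_l)$ has a non-zero integer multiple that is an $MU^*$-linear combination of the $u_\lambda$, plus an element of filtration greater than $\dim B_j$. The last term vanishes on $B_j$. Thus, inside the finitely generated group $\widetilde{MU}{}^t(B_j)$, the image of $\widetilde{MU}{}^t(B)$ has finite index in the image of $\widetilde{MU}{}^t(B_l)$. This proves the Mittag-Leffler condition.

Since $\tilde E^t(B)$ maps onto $\lim_j\tilde E^t(B_j)$, it follows that in any one degree $J_j$ and $J$ agree for large $j$. By Theorem 3.1, every $J_j$ is generated by its elements of degrees $0,1,\dots,d$. So $J_j=J$ as soon as they agree in these finitely many degrees.

Finally, by Theorem 2.1 the module $J_j$ for $K(n)$ is spanned by the image of the module $J_j$ for $P(n)$. Hence any $j$ that works for $P(n)$ works for $K(n)$. □

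**Proposition 3.3.** *Let $g$ be an $A$-fixed map.*

*(a) For large $j$, the maps $g$ and $g_j$ have the same image in $E_T^*(T/A_+\wedge S^d)$. This image is $R_A\otimes_{E^*}J_j$, and is a perfect $R_T$-module.*

*(b) Either $g^*$ is onto in both $P(n)_T^*$ and $K(n)_T^*$ for all large $n$, or it is zero in both for all large $n$.*

*Proof.* We have $E_T^*(T/A_+\wedge S^d)=R_A\otimes_{E^*}\tilde E^*(S^d)$. By Proposition 2.2(a), (c),
$$R_A\otimes J\subseteq\mathrm{Im}\,g^*\subseteq\mathrm{Im}\,g_j^*=R_A\otimes J_j.$$
The module $J_j$ is finitely presented, so (a) follows from Lemma 3.2 and Proposition 2.2(b).

For (b), take $E=P(n)$ with $2(p^n-1)>d$. The non-zero elements of $\tilde E^*(S^d)$ of non-negative degree are then generators, so $J$ is either zero or everything. If it is everything for one such $n$, the maps $P(n)\to P(n')\to K(n')$ show that it is everything for $P(n')$ and $K(n')$ whenever $n'\ge n$. Otherwise it is zero for all such $n$, and then it is zero for $K(n)$ too, by Lemma 3.2 and Theorem 2.1. Now apply (a). □

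## 4. An induction theorem.

Let $\mathcal S$ be the Spanier–Whitehead category of finite $T$-complexes, formed by inverting only the suspension with trivial action. It is a triangulated category, and each of its morphisms is represented, after enough suspensions, by a based $T$-map. Let $\mathcal M$ be an abelian category of $\mathbb Z$-graded or $\mathbb Z/2$-graded objects.

**Definition.** A *theory* is a contravariant functor $h\colon\mathcal S\to\mathcal M$ that takes suspension to the shift of grading and exact triangles to exact sequences. An *orientation* of $h$ is a family of commuting natural operations $e(\chi)$ of degree two, compatible with suspension and indexed by the characters $\chi$ of $T$, with the following property. If $V=\chi_1\oplus\dots\oplus\chi_s$ has unit sphere $S(V)$, and $e(V)=e(\chi_1)\cdots e(\chi_s)$, then for every $W$

$$\ker\bigl(h(W)\to h(W\wedge S(V)_+)\bigr)=e(V)\,h(W).\tag{2}$$

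By the Gysin sequence, multiplication by Euler classes orients the theory $E^*_T$.

**Definition.** A subobject of $h(X)$ is *geometric* if it is the image of $f^*$ for some morphism $f\colon X\to Y$ in $\mathcal S$. A class $\mathcal P$ of objects of $\mathcal M$ is *admissible* if it contains $0$, is closed under isomorphisms and shifts, and contains all three terms of a short exact sequence whenever it contains two.

By completing morphisms to triangles, one sees that the geometric subobjects of $h(X)$ are also precisely the kernels of the maps induced by morphisms $W\to X$. The first description shows that images of geometric subobjects under induced maps are geometric. The second shows the same for inverse images. Both $0$ and $h(X)$ are geometric.

**Theorem 4.1.** *Let $h$ be an oriented theory and $\mathcal P$ an admissible class. Let $\mathcal F$ be a family of closed subgroups of $T$ that contains all closed subgroups of its members. Suppose that for each $A\in\mathcal F$ and each $A$-fixed map $g\colon T/A_+\wedge S^d\to Z$:*

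*(i) $\mathrm{Im}\,g^*$ lies in $\mathcal P$;*

*(ii) $\mathrm{Im}\,g^*=\mathrm{Im}\,u^*$ for some map $u\colon T/A_+\wedge S^d\to W$ to a finite $T$-complex whose cells have isotropy groups contained in $A$.*

*If the cells of $X$ have isotropy groups in $\mathcal F$, then every geometric subobject of $h(X)$ lies in $\mathcal P$.*

The use of Euler classes to discard everything except a fixed set is familiar from the localization theorems, for example those in [3, 20]. Geometric subobjects come from Freyd's abelian envelope of a triangulated category [5]. The point here is to carry all of them through the induction, rather than just the objects $h(X)$.

Call $X$ *tame* if every geometric subobject of $h(X)$ lies in $\mathcal P$. Tameness is unaffected by suspension.

**Lemma 4.2.** *If $X'\xrightarrow{i}X\xrightarrow{j}X''$ is part of an exact triangle, and $X'$ and $X''$ are tame, then $X$ is tame.*

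*Proof.* For geometric $M\subseteq h(X)$ there is an exact sequence
$$0\to\ker j^*\to(j^*)^{-1}M\to M\to i^*M\to0.$$
The first two terms are geometric in $h(X'')$, and the last is geometric in $h(X')$. Hence $M\in\mathcal P$. □

*Proof of the theorem.* By the lemma it suffices to show that $T/A_+$ is tame for each $A\in\mathcal F$. The closed subgroups of $T$ satisfy the descending chain condition, so we may assume that $T/C_+$ is tame for each proper closed subgroup $C$ of $A$.

After suspending, a geometric subobject of $h(T/A_+)$ has the form $M=\mathrm{Im}\,f^*$, for a based $T$-map $f\colon T/A_+\wedge S^d\to Y$ to a finite $T$-CW complex. Since $T$ is abelian, $Y^A$ is a $T$-subcomplex of $Y$, and $f$ factors through an $A$-fixed map $g$ with target $Y^A$. Put $M'=\mathrm{Im}\,g^*$. Then $M\subseteq M'$, and $M'\in\mathcal P$ by (i). It remains to show that $M'/M\in\mathcal P$.

The isotropy group $C$ of a cell of $Y/Y^A$ does not contain $A$. So there is a character $\chi$ of $T$ that is trivial on $C$ and non-trivial on $A$. The projection $T/C\times S(\chi)\to T/C$ has an equivariant section, so $e(\chi)$ kills $h(T/C_+)$, by (2).

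Let $V$ be the sum of these characters, one for each cell. Then $V^A=0$, and induction on cells shows that $e(V)$ kills $h(Y/Y^A)$. Thus $e(V)h(Y^A)$ lies in the image of $h(Y)$, and therefore
$$e(V)M'\subseteq M.$$

Take $u$ and $W$ as in (ii). Then $L=(u^*)^{-1}M$ is a geometric subobject of $h(W)$, and it contains $e(V)h(W)$. Let $\pi\colon W\wedge S(V)_+\to W$ be the projection. By (2), $L$ contains $\ker\pi^*$, and so
$$M'/M\;\cong\;h(W)/L\;\cong\;\pi^*h(W)/\pi^*L.$$
The group $A$ fixes no point of $S(V)$, so the cells of $W\wedge S(V)_+$ have isotropy groups that are proper subgroups of $A$. By induction and Lemma 4.2, this complex is tame. Hence $\pi^*h(W)$ and $\pi^*L$ lie in $\mathcal P$, and so does their quotient. □

## 5. Finiteness over the Chern subring.

**Theorem 5.1.** *Let $E$ be $MU$ or $P(n)$, and let $f\colon X\to Y$ be a map of finite $U$-CW complexes. Then $E^*(X_{hU})$, and the kernel, image and cokernel of*
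$$f^*\colon E^*(Y_{hU})\to E^*(X_{hU}),$$
*have finite resolutions by finitely generated free $E^*(BU)$-modules.*

*Proof.* Apply Theorem 4.1 to $h=E^*_T$, with $\mathcal P$ the class of perfect $R_T$-modules and $\mathcal F$ the family of all closed subgroups. Both hypotheses hold by Proposition 3.3(a), with $u=g_j$. Hence $E^*(X_{hT})$, $E^*(Y_{hT})$ and the image of the map between them are perfect over $R_T$. So are its kernel and cokernel.

Since $R_T$ is free of finite rank over $R_U$, these modules are perfect over $R_U$. By (1), each contains the corresponding module for $U$ as a direct summand. □

**Corollary 5.2.** *Let $G$ be a compact Lie group with a faithful representation of dimension $N$, and let $X$ be a finite $G$-CW complex. Then $MU^*(X_{hG})$, and in particular $MU^*(BG)$, has a finite resolution by finitely generated free $MU^*[[c_1,\dots,c_N]]$-modules. The same holds with $P(n)$ in place of $MU$.*

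*If $G$ is finite, the ideal of power series relations among the cobordism Chern classes of its irreducible representations is finitely generated.*

*Proof.* For the first part, apply the theorem to $U(N)\times_GX$. For the second, let $U$ have one factor for each irreducible representation, and apply the theorem to the map from $U/G$ to a point. □

**Remark.** Finite generation was known for complete theories with Noetherian coefficients, such as Morava E-theory [9, 10]. For cobordism it could be read off from calculations for particular groups, as in [13, 15, 24]. The completion theorems of [8, 17] apply to all $G$, but they express $MU^*(BG)$ in terms of the equivariant cobordism ring, which is itself not Noetherian.

Let $M=MU^*(BG)$, and let $M_j$ be its image in the cobordism of the $j$-skeleton of $BG$, for a model with finite skeleta. Totaro [25, §2] defines $MU^*(BG)\otimes_{MU^*}\mathbb Z$ to be the graded ring $\lim_j(M_j\otimes_{MU^*}\mathbb Z)$. We denote it by $\overline M$.

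**Corollary 5.3.** *For every compact Lie group $G$, the ring $MU^*(BG)\otimes_{MU^*}\mathbb Z$ is a finitely generated module over $\mathbb Z[c_1,\dots,c_N]$. As a ring it is generated by finitely many elements of positive degree.*

*Proof.* Let $R=MU^*[[c_1,\dots,c_N]]$, and let $I$ be the kernel of $R\to\mathbb Z[c_1,\dots,c_N]$. The $c_i$ are nilpotent on each skeleton, so $M_j\otimes_{MU^*}\mathbb Z=M_j/IM_j$. We claim that $\overline M=M/IM$.

By Corollary 5.2 there is a surjection $F\to M$ with $F$ a finitely generated free $R$-module. Fix a degree $t$. The group $F^t$ is a countable product of countable discrete groups, and $M^t=\lim_jM_j^t$ by [16]. Thus $F^t\to M^t$ is a continuous surjective homomorphism of Polish groups, and so it is open.

As $(IF)^t$ is open in $F^t$, it follows that $(IM)^t$ contains the kernel of $M^t\to M^t_j$ for large $j$. This proves the claim, and hence the first assertion.

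Totaro shows in [25, §2] that $\overline M$ is unchanged if $M_j$ is replaced by the whole cobordism ring of the $j$-skeleton. By Theorem 3.1, $\overline M$ is therefore zero in negative degrees and $\mathbb Z$ in degree zero. □

For an algebraically closed field $k$ of characteristic $p$, the homomorphisms $\overline M/p\to k$ thus form an affine variety. We can identify it; compare [24] for Quillen-type results in Brown–Peterson cohomology. Recall from [7] two categories whose objects are the elementary abelian $p$-subgroups of $G$. The morphisms of $\mathcal A$ are the homomorphisms induced by conjugation. Those of $\mathcal A'$ are the homomorphisms that send each element to one of its conjugates.

**Corollary 5.4.** *The kernel of $\overline M/p\to H^*(BG;\mathbb F_p)$ is a nilpotent ideal. The variety of the Chern subring of $\overline M/p$ is $\mathrm{colim}_{\mathcal A'}(-)\otimes k$. If $G$ is finite, the variety of $\overline M/p$ is $\mathrm{colim}_{\mathcal A}(-)\otimes k$.*

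*Proof.* Take $U=U(N)$, and let $\mathfrak a$ be the kernel of $R_T\to\mathbb F_p[x_1,\dots,x_N]$. For $A\le T$, in the coordinates of Proposition 2.2,
$$R_A/\mathfrak aR_A=\mathbb F_p[x_1,\dots,x_N]/(a_1x_1,\dots,a_qx_q),$$
and this ring embeds in $H^*(BA;\mathbb F_p)$.

Build $U/G$ by attaching $T$-cells one at a time, of types $T/A_1,\dots,T/A_s$. Suppose that $z_1,\dots,z_s\in M$ vanish in $H^*(BG;\mathbb F_p)$, and pull them back to $(U/G)_{hT}$. For each $i$ there is an $r_i\in\mathfrak a$ such that $z_i-r_i$ restricts to zero on the $i$th cell. Induction on cells gives $\prod(z_i-r_i)=0$. By (1), $z_1\cdots z_s$ then vanishes in $\mathbb F_p[x]\otimes_{\mathbb F_p[c]}\overline M/p$, and hence in $\overline M/p$.

The second assertion now follows from [7, Proposition 7.1]. For finite $G$, the image of $\overline M/p$ contains the closure of the Chern subring under transfers, so the third follows from [7, Theorem 8.1 and Corollary 8.3]. □

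## 6. Large heights.

When all the Morava K-theories of a space are concentrated in even degrees, Ravenel, Wilson and Yagita [22] recover them from Brown–Peterson cohomology by a change of coefficients. For classifying spaces, such a description holds from some height onwards without any evenness hypothesis.

**Theorem 6.1.** *Let $G$ be a closed subgroup of $U$, and let $X$ be a finite $G$-CW complex. There is an $m\geq1$ such that for all $n\ge m$:*

*(a) $v_n$ acts injectively on $P(n)^*(X_{hG})$, with cokernel $P(n+1)^*(X_{hG})$;*

*(b) $K(n)^*(X_{hG})\cong K(n)^*(BU)\otimes_{P(m)^*(BU)}P(m)^*(X_{hG})$.*

By Theorem 5.1, the module $P(m)^*(X_{hG})$ has a finite presentation. Part (b) says that the same generators and relations present $K(n)^*(X_{hG})$ for every $n\ge m$.

To treat all large $n$ together we use the following device. If $\mathcal N$ is an abelian category, the category of *germs* in $\mathcal N$ has as objects the sequences $(M_n)_{n\ge1}$ of objects of $\mathcal N$. A morphism is a sequence of morphisms defined for large $n$, two such being identified if they agree for large $n$. This category is abelian, with kernels and cokernels formed termwise.

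*Proof of the theorem.* For a finite $T$-complex $Y$, let $h(Y)$ be the germ of the sequence of three-term complexes
$$P(n)_T^*(Y)\xrightarrow{\ v_n\ }P(n)^*_T(Y)\longrightarrow P(n+1)^*_T(Y),$$
with the first term regraded so that $v_n$ has degree zero. This is an oriented theory. Let $\mathcal P$ consist of the germs that are short exact sequences for large $n$. The long exact homology sequence shows that $\mathcal P$ is admissible.

By Proposition 2.2, $P(n)^*(BA)$ is concentrated in even degrees for every $n$, so $h(T/A_+)\in\mathcal P$. By Proposition 3.3(b), an $A$-fixed map induces either an epimorphism or zero in $h$. So hypothesis (i) of Theorem 4.1 holds, and (ii) holds with $u$ either the identity or the map to a point.

Hence $v_n$ acts injectively on $P(n)^*((U\times_GX)_{hT})$ for large $n$. By (1) it acts injectively on $P(n)^*(X_{hG})$, and the cofibre sequence identifies the cokernel. This proves (a).

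For (b), fix any $n\geq1$. Use the letter $R$ for rings formed with $P(n)$, and $R'$ for those formed with $K(n)$. Let $\mathcal M$ be the category of $R_T$-linear maps $M\to M'$ from an $R_T$-module to an $R'_T$-module. Let $h(Y)$ be the map $P(n)_T^*(Y)\to K(n)^*_T(Y)$. Let $\mathcal P$ consist of the objects for which $R'_T\otimes^{\mathbf L}_{R_T}M\to M'$ is a quasi-isomorphism. This class is admissible.

For an $A$-fixed map $g$, Proposition 3.3(a) gives hypothesis (ii). It also identifies $\mathrm{Im}\,g^*$ with $R_A\otimes J_j\to R'_A\otimes J'_j$, where $J_j$ and $J'_j$ are the images for $S^d\to B_j$ in the two theories. By Proposition 2.2(a) and Theorem 2.1,
$$R'_T\otimes^{\mathbf L}_{R_T}(R_A\otimes_{P(n)^*}J_j)\simeq R'_A\otimes^{\mathbf L}_{P(n)^*}J_j\simeq R'_A\otimes_{K(n)^*}J'_j,$$
which is hypothesis (i).

Theorem 4.1 and (1) now give
$$K(n)^*(X_{hG})\cong R'_U\otimes_{R_U}P(n)^*(X_{hG}).$$
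For $n\ge m$, part (a) gives $P(n)^*(X_{hG})=P(m)^*(X_{hG})/(v_m,\dots,v_{n-1})$, and (b) follows. □

## 7. The rank of Morava K-theory.

In this section $G$ is finite. For a finite $G$-CW complex $X$, write $d_n^0(G,X)$ and $d^1_n(G,X)$ for the ranks over $K(n)^*$ of the even and odd parts of $K(n)^*(X_{hG})$. We omit $X$ when it is a point. We identify a homomorphism $\alpha\colon\mathbb Z_p^r\to G$ with an $r$-tuple of commuting elements of $p$-power order.

**Theorem 7.1.** *There are an integer $m$ and polynomials $\Phi_0,\Phi_1$ with rational coefficients such that, for all $n\ge m$, all $r\ge0$ and $\epsilon=0,1$,*
$$d^\epsilon_{n+r}(G,X)=\sum_{\alpha\in\mathrm{Hom}(\mathbb Z_p^r,G)/G}d^\epsilon_n\bigl(C_G(\alpha),X^\alpha\bigr)=\Phi_\epsilon(p^{n+r}).$$

The sum has the same shape as the targets of the character maps of Hopkins–Kuhn–Ravenel [10] and Stapleton [23]. Those maps become isomorphisms only after a change of coefficients that can destroy torsion in Morava E-theory, so they do not by themselves give the separate ranks. Our proof does not use them.

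Let $k_n(Y)$ be the $\mathbb Z/2$-graded $\mathbb F_p$-vector space obtained from $K(n)_T^*(Y)$ by setting $v_n=1$. Let $T_p$ be the group of elements of $p$-power order in $T$, and put
$$h_{n,r}(Y)=\bigoplus_{t\in(T_p)^r}k_n(Y^t).$$
In particular $h_{n,0}=k_n$.

**Lemma 7.2.** *Let $f\colon Y\to Y'$ be a map of finite $T$-complexes, where the cells of $Y$ have finite isotropy groups. There are an integer $m$ and polynomials $\phi_0,\phi_1$ with integer coefficients such that the image of $f^*$ in $h_{n,r}(Y)$ has dimension $\phi_\epsilon(p^{n+r})$ in parity $\epsilon$, for all $n\ge m$ and all $r\ge0$.*

*Proof.* Let $\mathcal N$ be the category of families $(M_r)_{r\geq0}$ of $\mathbb Z/2$-graded vector spaces. Let $h(Y)$ be the germ in $\mathcal N$ whose $n$th term is $(h_{n,r}(Y))_{r\geq0}$. Taking fixed points preserves cofibre sequences and suspensions, so $h$ is a theory.

On the summand indexed by $t$, let $e(\chi)$ act as the Euler class of $\chi$ if $\chi$ is trivial on every entry of $t$, and as the identity otherwise. Since $(W\wedge S(V)_+)^t=W^t\wedge S(V^t)_+$, this is an orientation.

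Let $\mathcal P$ consist of the germs $(M_{n,r})$ for which there are integer polynomials $\phi_\epsilon$ with $\dim M^\epsilon_{n,r}=\phi_\epsilon(p^{n+r})$ for all large $n$ and all $r$. This class is admissible. Let $\mathcal F$ be the family of finite subgroups of $T$.

Let $A\in\mathcal F$ have Sylow $p$-subgroup $A_p$, of order $p^a$. The set $(T/A)^t$ is all of $T/A$ if $t\in(A_p)^r$, and is empty otherwise. By Proposition 2.2(a), $K(n)^*(BA)$ has rank $p^{an}$. So $h_{n,r}(T/A_+)$ is even, of dimension $(p^{n+r})^a$, and $h(T/A_+)\in\mathcal P$.

If $g$ is an $A$-fixed map and $t\in(A_p)^r$, the restriction of $g$ to $t$-fixed points is $g$ itself. By Proposition 3.3(b), $g$ therefore induces either an epimorphism or zero in $h$. Both hypotheses of Theorem 4.1 follow, as in the proof of Theorem 6.1(a). □

*Proof of the theorem.* Embed $G$ in $U$, and put $Y=U\times_GX$. The torus acts on $Y$ with finite isotropy groups. Let
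$$\Omega=\{(t,\alpha,u,x)\in(T_p)^r\times G^r\times U\times X\;:\;t_iu=u\alpha_i\text{ and }\alpha_ix=x\text{ for all }i\}.$$
The group $T\times G$ acts on $\Omega$ by $(s,g)(t,\alpha,u,x)=(t,g\alpha g^{-1},sug^{-1},gx)$, and each factor acts freely. The quotient by $G$ is $\coprod_tY^t$. The quotient by $T$ is $\coprod_\alpha(T\backslash U)^\alpha\times X^\alpha$, where $\alpha$ runs over $\mathrm{Hom}(\mathbb Z_p^r,G)$. Hence
$$\coprod_t\,(Y^t)_{hT}\;\simeq\coprod_{\alpha\in\mathrm{Hom}(\mathbb Z_p^r,G)/G}\bigl((T\backslash U)^\alpha\times X^\alpha\bigr)_{hC_G(\alpha)}.$$

The centralizer $L=C_U(\alpha)$ is a product of unitary groups, and it contains $C_G(\alpha)$. If its Weyl group has order $w_L$, then $(T\backslash U)^\alpha$ is a disjoint union of $w/w_L$ copies of the flag manifold of $L$. Applying (1) to $L$ gives
$$\dim h^\epsilon_{n,r}(Y_+)=w\sum_{\alpha\in\mathrm{Hom}(\mathbb Z_p^r,G)/G} d_n^\epsilon\bigl(C_G(\alpha),X^\alpha\bigr).$$

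By Lemma 7.2 for the identity of $Y_+$, the left side is $\phi_\epsilon(p^{n+r})$ when $n\ge m$. Put $\Phi_\epsilon=\phi_\epsilon/w$, and compare the pairs $(n,r)$ and $(n+r,0)$. □

**Corollary 7.3.** *For $m$ as in the theorem, with $X$ a point, and for $n\ge m$,*
$$d_n^\epsilon(G)=\sum_A\frac{d_m^\epsilon(C_G(A))}{|N_G(A):C_G(A)|}\;|A|^{n-m}\prod_{0\le i<\mathrm{rank}\,A}(1-p^{i+m-n}),$$
*where $A$ runs over the conjugacy classes of abelian $p$-subgroups of $G$. In particular, if the largest such subgroup has order $p^a$, then $\Phi_0$ has degree $a$.*

*Proof.* Group the homomorphisms $\mathbb Z_p^{n-m}\to G$ according to their images. There are $|A|^r\prod_{i<\mathrm{rank}\,A}(1-p^{i-r})$ surjections from $\mathbb Z_p^r$ to $A$, and $N_G(A)/C_G(A)$ permutes them freely. The last assertion holds because $d^0_m(C_G(A))>0$. □

**Remark.** The restriction to large $n$ is necessary. One has $d^1_1(H)=0$ for every finite group $H$, whereas Kriz [14] showed that $d^1_2(G)\ne0$ when $p=3$ and $G$ is a Sylow $3$-subgroup of $GL_4(\mathbb F_3)$. So the formula of Theorem 7.1 fails for this group when $n=r=1$.

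**Remark.** Let $\Gamma$ be a discrete group with a cocompact classifying space $Z$ for proper actions, and with a torsion-free normal subgroup $\Gamma'$ of finite index. Then $B\Gamma\simeq X_{hG}$ for $G=\Gamma/\Gamma'$ and $X=Z/\Gamma'$. Thus Corollary 5.2 and Theorems 6.1 and 7.1 also apply to arithmetic groups and mapping class groups.

We finish with the Chern subring $\mathrm{Ch}_n(G)$, the $K(n)^*$-subalgebra of $K(n)^*(BG)$ generated by the Chern classes of all representations. Embed $G$ in the group $U$ that has one factor for each irreducible representation. The Chern classes are nilpotent in $K(n)^*(BG)$, so $\mathrm{Ch}_n(G)$ is the image of $K(n)^*(BU)$.

**Definition.** Two homomorphisms $\alpha,\beta\colon\mathbb Z_p^r\to G$ are *elementwise conjugate* if $\alpha(z)$ is conjugate to $\beta(z)$ in $G$ for each $z$.

This is the relation that defines the category $\mathcal A'$. By character theory, it holds if and only if $\alpha$ and $\beta$ are conjugate in $U$.

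Let $\xi$ be an equivalence class, choose $\alpha\in\xi$, and put $L=C_U(\alpha)$. The set $(U/G)^\alpha$ has one $L$-orbit for each $G$-conjugacy class of elements $\beta=u^{-1}\alpha u$ of $\xi$, with isotropy group $uC_G(\beta)u^{-1}$. Let $\gamma_n(\xi)$ be the rank of the image of
$$K(n)^*(BL)\longrightarrow K(n)^*\bigl(((U/G)^\alpha)_{hL}\bigr)\cong\prod_{\beta\in\xi/G}K(n)^*(BC_G(\beta)).$$

**Theorem 7.4.** *There is an $m$ such that, for $n\ge m$ and $r\ge0$,*
$$\mathrm{rank}\,\mathrm{Ch}_{n+r}(G)=\sum_\xi\gamma_n(\xi),$$
*where $\xi$ runs over the elementwise conjugacy classes of homomorphisms $\mathbb Z_p^r\to G$. For $n\ge m$, the rank of $\mathrm{Ch}_n(G)$ is a polynomial in $p^n$. Its ratio to the rank of $K(n)^*(BG)$ tends to a positive rational number as $n\to\infty$.*

*Proof.* Apply Lemma 7.2 to $U/G_+\to S^0$. A tuple $t$ contributes only if it is conjugate in $U$ to the members of some class $\xi$. Each $\xi$ arises from $w/w_L$ tuples $t$. By (1) for the group $C_U(t)$, each of these contributes an even image of dimension $w_L\gamma_n(\xi)$. Thus $w\sum_\xi\gamma_n(\xi)=\phi_0(p^{n+r})$ for $n\geq m$. For $r=0$ the sum is the rank of $\mathrm{Ch}_n(G)$, and the first two assertions follow.

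By Theorems 5.1 and 6.1, there is an $s$ such that $K(n)^*(BG)$ is generated by $s$ elements over $\mathrm{Ch}_n(G)$ for all large $n$. The ratio therefore lies between $1/s$ and $1$. It is a quotient of two polynomials in $p^n$ with rational coefficients, so it converges to a positive rational number. □

**Example.** Let $p=2$ and $G=A_4$, with normal four-group $V$. There are $(2^r-1)(2^r-2)$ surjections $\mathbb Z_2^r\to V$. They fall into conjugacy classes of size three, and into elementwise conjugacy classes of size six.

For each surjection, $L$ is a torus and both $L$-orbits in $(U/G)^\alpha$ are copies of $L/V$. Hence $\gamma_n(\xi)=4^n$. The other homomorphisms contribute terms of lower order. So $\mathrm{Ch}_n(G)$ has rank asymptotic to $4^n/6$, while $K(n)^*(BG)$ has rank asymptotic to $4^n/3$.

In the limit, Chern classes account for half of the Morava K-theory of $BA_4$. This matches the example in [7, §4], where the variety of $H^*(BA_4;\mathbb F_2)$ maps generically two-to-one onto that of its Chern subring.
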